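\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Kvir}{K^{\mathrm{vir}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}

\title{A Holomorphic Two-Form and the Kodaira Dimension\\ of Spaces of Rational Curves on Cubic Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

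\begin{document}
\maketitle

\begin{abstract}
We prove that the space of rational curves of degree $e$ on any smooth complex cubic fourfold is of general type for every $e\geq 8$. The proof uses the degeneracy of a holomorphic two-form to control the singularities of the Kontsevich space, and the syzygies of the curves to show that its virtual canonical class is big.
\end{abstract}

\section{Introduction}

The spaces of rational curves on a Fano variety, and their compactifications by stable maps, are basic tools in the study of its geometry. Their own birational type varies widely. They are rational for homogeneous varieties~\cite{KP}, and rationally connected for general hypersurfaces whose degree is small compared to their dimension~\cite{HS}. For a cubic threefold, Harris, Roth and Starr~\cite{HRS} showed that in degrees up to five the maximal rationally connected (mrc) fibration is the Abel--Jacobi map. They asked what the mrc quotient is for a cubic fourfold.

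Throughout the paper $X=\{F=0\}\subset\PP^5$ is a smooth complex cubic fourfold, and $M_e=\Mbar_{0,0}(X,e)$ is the coarse moduli space of genus zero stable maps of degree~$e$. By a theorem of Coskun and Starr~\cite{CS}, it is irreducible of dimension $3e+1$. It is therefore birational to the space of smooth rational curves of degree~$e$ on~$X$. Its Kodaira dimension means that of a smooth projective model.

\subsection{The two-form}

The Hodge group $H^{3,1}(X)$ is one-dimensional, and its generator induces a holomorphic two-form $\sigma$ on every smooth projective model of~$M_e$. For $e=1$ this is the symplectic form of Beauville and Donagi~\cite{BD}. For $e=3$ it comes from the symplectic eightfold of Lehn, Lehn, Sorger and van Straten~\cite{LLSvS}.

De Jong and Starr~\cite{dJS} studied $\sigma$ in all degrees. For a general cubic they proved that it is generically non-degenerate if $e\geq5$ is odd, and that its kernel is generically a line if $e\geq 6$ is even. In the first case the top power of $\sigma$ is a non-zero canonical form, so the Kodaira dimension is non-negative. In the second case the mrc fibration has fibres of dimension at most one.

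\subsection{The Kodaira dimension problem}

These results leave open the value of the Kodaira dimension and, in even degree, whether $M_e$ is uniruled. We answer both questions in all degrees $e\geq 8$.

\begin{Theorem}\label{thm:main}
Let $X\subset\PP^5$ be any smooth complex cubic fourfold and let $e\geq 8$. Then $M_e$ is of general type.
\end{Theorem}

\begin{Remark}
In particular, for $e\geq8$ the space $M_e$ is its own mrc quotient. For odd $e\geq 9$ it carries a generically non-degenerate holomorphic two-form, but it is not birational to a hyperk\"ahler manifold. The theorem fails for $e\leq4$: the variety $M_1$ has trivial canonical class, and $M_2$, $M_3$, $M_4$ are uniruled, see~\cite{dJS}. We do not decide the cases $e=5,6,7$.
\end{Remark}

The problem has been studied for other hypersurfaces of degree $d$ in $\PP^n$. Starr~\cite{Starr} computed the canonical class of the Kontsevich space and showed that it is big in many cases. He also proved that the moduli stack has canonical singularities for a general hypersurface when $d+e\leq n$. For a cubic fourfold this means $e\leq2$. Beheshti~\cite{Beh} proved that the families of smooth rational curves sweeping out a smooth hypersurface are not uniruled when $(n+1)/2\leq d\leq n-3$, a range that just misses cubic fourfolds.

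The main obstacle in passing from a big canonical class to general type is the singular locus of~$M_e$. We do not bound the discrepancies of these singularities. We show instead that $\sigma$ drops rank along every divisor lying over them. The resulting zeros can then absorb poles of any order.

\subsection{Organization of the paper}

Section~\ref{sec:form} defines the two-form and gives its generic rank. Section~\ref{sec:criterion} contains a criterion for a variety with a two-form to be of general type. In Section~\ref{sec:rank} we bound the rank of $\sigma$ on families of stable maps that are obstructed or have automorphisms. In Section~\ref{sec:class} we show that the virtual canonical class is big and deduce Theorem~\ref{thm:main}. Appendix~\ref{sec:splitting} determines two splitting types along a general curve.

\section{Definition of the two-form}\label{sec:form}

We first recall the dimension estimates that we need.

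\begin{Theorem}[Coskun--Starr {\cite[Theorem~1.1 and Section~2]{CS}}]\label{thm:CS}
For every $e\geq1$ the space $M_e$ is irreducible of dimension $3e+1$. The fibre of $\ev\colon\Mbar_{0,1}(X,e)\to X$ has dimension at most $3e-2$ over every point outside the finite set of Eckardt points, and at most $3e-1$ over these points.
\end{Theorem}

A map $f\colon\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated, and \emph{very free} if $f^*T_X$ is ample. The general member of a family of rational curves sweeping out $X$ is free. Two general points of $X$ are joined by a conic. Attaching free lines and smoothing, we see that the general member of $M_e$ is a very free embedding for every $e\geq 2$, see~\cite[Sections~II.3 and~II.7]{Kol}. Every line $L\subset X$ satisfies $H^1(L,T_X|_L)=0$, and the non-free lines form a family of dimension at most two~\cite[Sections~6 and~7]{CG}.

Let $\alpha\in H^1(X,T_X(-3))=H^1(X,\Omega_X^3)$ be the class of the extension
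\[
0\to T_X\to T_{\PP^5}|_X\to\cO_X(3)\to0 .
\]

\begin{Definition}
Let $T$ be a smooth irreducible variety with a family of one-cycles on $X$, for instance the cycles $f_*[C]$ of a family of stable maps. Let $\overline T$ be a smooth projective compactification. The closure of the family in $\overline T\times X$ induces a map $H^{3,1}(X)\to H^{2,0}(\overline T)$. We denote by $\sigma_T$ the restriction to $T$ of the image of $\alpha$, and by $\rk\sigma_T$ its rank at a general point.
\end{Definition}

The construction goes back to Mumford~\cite{Mum}, and is carried out for stable maps in~\cite{dJS}. It has the following standard properties.
\begin{enumerate}\itemsep=0pt
\item[(P1)] The form $\sigma_T$ is additive in the cycle. It commutes with the pull-back of families of stable maps, and with dominant pull-back of families of cycles. In particular, $\rk\sigma_T$ is at most the dimension of the image of $T$ in the Chow variety of~$X$.
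\item[(P2)] If the cycles are pushed forward along a morphism $\widetilde Y\to X$ from a smooth projective variety, then $\sigma_T$ is induced by the pull-back of $\alpha$ to $H^{3,1}(\widetilde Y)$.
\item[(P3)] Let $C\subset X$ be a smooth free rational curve with normal bundle $N$, and let $H=\cO_X(1)|_C$. Let $\alpha_C\in H^1(C,N\otimes H^{-3})$ be the image of $\alpha$. Up to a non-zero constant, the form on the tangent space $H^0(C,N)$ of $M_e$ is
\[
(s,s')\mapsto s\wedge s'\wedge\alpha_C\in H^1(C,\det N\otimes H^{-3})=H^1(C,\omega_C)=\C .
\]
\end{enumerate}

We fix a resolution of singularities $\nu\colon W\to M_e$, with $W$ projective. The universal family exists over a dense open subset of $W$, and it defines a holomorphic two-form $\sigma$ on~$W$.

The rank of $\sigma$ depends on the second part of the next proposition. The first part is needed in Section~\ref{sec:class}. We write $\cO(k)$ for the line bundle of degree $k$ on $C\cong\PP^1$, so that $H\cong\cO(e)$. A bundle on $C$ is \emph{balanced} if the degrees of its summands differ by at most one.

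\begin{Proposition}\label{prop:splitting}
Let $C$ be a general member of $M_e$.
\begin{enumerate}\itemsep=0pt
\item[$i)$] The bundle $\Omega_{\PP^5}|_C\otimes H$ is balanced for every $e\geq1$.
\item[$ii)$] Let $e\geq5$. Then $N_{C/\PP^5}\otimes H^{-1}$ is isomorphic to $\cO(k)^{4}$ if $e=2k+1$, and to $\cO(k)^2\oplus\cO(k+1)^2$ if $e=2k+2$.
\end{enumerate}
\end{Proposition}

The proof is given in Appendix~\ref{sec:splitting}. The following consequence, and its reduction to the normal bundle sequence, are due to de Jong and Starr~\cite{dJS} when $X$ is general.

\begin{Corollary}\label{cor:rank}
For $e\geq5$ the generic rank of $\sigma$ is at least $3e=\dim W-1$.
\end{Corollary}

\begin{proof}
The class $\alpha_C$ is that of $0\to N\to N_{C/\PP^5}\to H^3\to0$. This sequence gives
\[
0\to\Lambda^2N\otimes H^{-3}\to\Lambda^2N_{C/\PP^5}\otimes H^{-3}\to N\to0,
\]
whose connecting homomorphism is $s\mapsto\pm\, s\wedge\alpha_C$. Since $\Lambda^2N\otimes H^{-3}\cong N^\vee\otimes\omega_C$, Serre duality and (P3) identify the kernel of this homomorphism with the kernel of $\sigma$. The latter is thus a quotient of $H^0(\Lambda^2N_{C/\PP^5}\otimes H^{-3})$. By Proposition~\ref{prop:splitting}, this bundle is $\cO(-1)^6$ for odd $e$, and $\cO\oplus\cO(-1)^4\oplus\cO(-2)$ for even~$e$.
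\end{proof}

\section{A criterion for general type from a two-form}\label{sec:criterion}

In this section we show that poles along the degeneracy divisor of a two-form can be ignored when testing for general type.

\begin{Proposition}\label{prop:criterion}
Let $V$ be a smooth projective variety of dimension $n$, with a holomorphic two-form $\tau$ of generic rank $2r\geq n-1$. Let $Z$ be the divisorial part of the zero scheme of $\tau^r$. If $K_V+bZ$ is big for some integer $b\geq0$, then $K_V$ is big.
\end{Proposition}

\begin{proof}
Since $(b+1)K_V=(K_V+bZ)+b(K_V-Z)$, it is enough to show that $K_V-Z$ is pseudoeffective. If $n=2r$, then $Z\sim K_V$ and we are done. Let $n=2r+1$.

We claim that $V$ is not uniruled. Otherwise, take a free rational curve $g\colon\PP^1\to V$ through a general point. Then $\tau^r$ gives a non-zero section of the bundle $g^*\Omega_V^{2r}$. All summands of this bundle have non-positive degree, so the section vanishes nowhere. Hence the curve is disjoint from $Z$, and
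\[
\deg g^*(K_V+bZ)=\deg g^*K_V<0 .
\]
This is impossible for a big divisor and a curve whose deformations cover $V$.

By~\cite{BDPP}, the class $K_V$ is therefore pseudoeffective. By the theorem of Campana and P\u{a}un~\cite{CP}, the determinant of every torsion-free quotient of $\Omega^1_V$ is then pseudoeffective too. The wedge product with $\tau^r$ defines a map $\Omega^1_V\to\cO_V(K_V-Z)$ that is surjective in codimension one. Its image is such a quotient, with determinant $K_V-Z$.
\end{proof}

\section{The rank of the two-form on special families}\label{sec:rank}

Let $U\subset M_e$ be the open subset of stable maps $f\colon C\to X$ that have no non-trivial automorphisms and satisfy $H^1(C,f^*T_X)=0$. It is smooth and non-empty. Our aim in this section is to show that $\sigma$ has small rank on the complement of~$U$.

\begin{Proposition}\label{prop:special}
Let $e\geq5$, and let $T$ be a smooth irreducible variety with a family of stable maps of degree $e$. If $\rk\sigma_T\geq3e-2$, then the general member of the family lies in $U$.
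\end{Proposition}

\begin{proof}
After shrinking $T$ and passing to an \'etale cover, we may assume that the irreducible components of the curves form smooth families over~$T$. We call a component a \emph{leaf} if it meets the rest of the curve in exactly one point. By stability, no leaf is contracted.

\emph{Step 1: a dimension count.} Consider a component $C_0$ of degree $m\geq1$. Let $d$ be the dimension of the family of image curves $f(C_0)$. The closure of $C\setminus C_0$ has $s\geq0$ connected components, of positive degrees $e_1,\dots,e_s$ with sum $e-m$. Mark each of them at its point of attachment. The $i$-th one is then a point of $\ev^{-1}(f(C_0))\subset\Mbar_{0,1}(X,e_i)$, and this locus has dimension at most $3e_i-1$ by Theorem~\ref{thm:CS}. Hence the cycles $f_*[C]$ vary in a family of dimension at most
\begin{equation}\label{eq:count}
d+3(e-m)-s .
\end{equation}
By (P1), this number is also an upper bound for $\rk\sigma_T$.

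\emph{Step 2: a non-free component is a leaf of degree one.} Suppose that $f|_{C_0}$ is not free for the general member. Let $\sigma_0$ be the form induced by the cycles $f_*[C_0]$. We claim that $d\leq2$ or $\sigma_0=0$.

Indeed, the curves $f(C_0)$ sweep out a proper subvariety $Y\subset X$, and the general one lifts to a resolution~$\widetilde Y$. If $H^{3,1}(\widetilde Y)=0$, then $\sigma_0=0$ by (P2). Otherwise $\widetilde Y$ is a uniruled threefold with $h^{2,0}=h^{3,1}\neq0$. Its mrc quotient is then a surface, which is not uniruled~\cite{GHS}. So our curves are the images of the fibres of the mrc fibration, and $d\leq2$. This proves the claim. Recall that $d\leq2$ also holds whenever $m=1$.

If $d\leq2$, then~\eqref{eq:count} gives $3e-2\leq3e+2-3m-s$. This forces $m=1$, and then $s=1$ because $e>1$.

It remains to exclude the case $m\geq2$, $\sigma_0=0$. The non-free maps lie in a proper closed subset of $M_m$, so $d\leq3m$, and~\eqref{eq:count} gives $\rk\sigma_T\leq3e-s$. On the other hand, $\sigma_T$ is now the sum of the forms induced by the $s$ remaining pieces. Therefore
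\[
\rk\sigma_T\leq\sum_{i=1}^s(3e_i+1)\leq3e-6+s .
\]
Adding the two bounds gives $\rk\sigma_T\leq3e-3$, a contradiction.

\emph{Step 3: the general member is unobstructed.} Suppose there are two non-free components. Both are leaves of degree one. Delete one of them and stabilize. In the resulting maps of degree $e-1$, the other is still a non-free leaf. By~\eqref{eq:count}, their cycles vary in dimension at most $2+3(e-2)-1=3e-5$. The deleted line has at most two moduli, so $\rk\sigma_T\leq3e-3$, a contradiction.

Thus $f^*T_X$ is globally generated on all components but at most one, and that one is a line, on which $H^1$ vanishes. Since $C$ is a tree, $H^1(C,f^*T_X)=0$.

\emph{Step 4: the general member has no automorphisms.} Suppose that $C_0$ is a multiple cover of a curve of degree $m'\leq m/2$. Then $d\leq3m'+1$, and~\eqref{eq:count} gives
\[
\rk\sigma_T\leq3e+1-3(m-m')-s .
\]
Either $s\geq1$, or $m=e$ and $m-m'\geq2$. In both cases the right-hand side is at most $3e-3$. So every non-contracted component maps birationally onto its image.

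Suppose next that two leaves, of degree $m$, have the same image. Delete one of them and stabilize. The resulting point of $M_{e-m}$ determines the cycle $f_*[C]$ up to finitely many choices. If $m\geq2$, this gives $\rk\sigma_T\leq3e-5$. If $m=1$, the resulting map has degree $e-1>1$ and a component of degree one. It then lies in the boundary of $M_{e-1}$, and $\rk\sigma_T\leq3e-3$. So distinct leaves have distinct images.

An automorphism of $f$ therefore preserves each leaf, and hence each component of the tree~$C$. It is the identity on the non-contracted components, because they map birationally. It is the identity on the contracted ones, because it fixes at least three nodes on each.
\end{proof}

\begin{Corollary}\label{cor:Z}
Let $e\geq5$, let $2r$ be the generic rank of $\sigma$, and let $Z\subset W$ be the divisorial part of the zero scheme of $\sigma^r$. Every prime divisor $D\subset W\setminus\nu^{-1}(U)$ is contained in $Z$.
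\end{Corollary}

\begin{proof}
If $D\not\subset Z$, then $\sigma$ has rank $2r$ at the general point of $D$. Its restriction to $D$ then has rank at least $2r-2$, which is at least $3e-2$ by Corollary~\ref{cor:rank}.

The moduli stack admits a finite cover by a scheme. So there is a generically finite surjection $W'\to W$ from a smooth projective variety carrying the family of stable maps. The pull-back of $\sigma$ is $\sigma_{W'}$, as the two agree on a dense open set. Let $T$ be the smooth locus of a prime divisor of $W'$ that dominates $D$. By (P1), we have $\rk\sigma_T\geq3e-2$. Proposition~\ref{prop:special} now says that $\nu(D)$ meets $U$, contrary to the assumption.
\end{proof}

\section{The virtual canonical class and its positivity}\label{sec:class}

We now turn to the canonical class of $U$. It is the restriction of a class on the larger space $P_e=\Mbar_{0,0}(\PP^5,e)$, which is normal and $\Q$-factorial. We assume $e\geq8$ in this section.

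\subsection{A formula for the canonical class}

Let $\Delta_m\subset P_e$, $1\leq m\leq e/2$, be the boundary divisor of curves with two components of degrees $m$ and $e-m$. Let $\cH$ be the class of the divisor of curves meeting a fixed linear subspace of codimension two. Define
\begin{equation}\label{eq:Kvir}
\Kvir=\frac{3(e-1)}{2e}\,\cH+\sum_{m}\left(\frac{3m(e-m)}{2e}-2\right)\Delta_m .
\end{equation}
The next lemma is a case of the formulas of~\cite{Starr,dJS2}. We recall the computation.

\begin{Lemma}\label{lem:K}
We have $K_U\sim_\Q\Kvir|_U$.
\end{Lemma}

\begin{proof}
Let $\pi$ be the universal curve, $f$ the universal map, $h=f^*c_1(\cO(1))$, and $\eta=\pi_*(h\cdot c_1(\omega_\pi))$. Then $\cH=\pi_*h^2$. The variety $U$ is smooth over the stack of prestable rational curves, with relative tangent bundle $\pi_*f^*T_X$. The canonical class of this stack is $-2$ times its boundary.

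In $K$-theory we have $T_X=6\cO_X(1)-\cO_X-\cO_X(3)$. Grothendieck--Riemann--Roch gives $c_1(R\pi_*f^*\cO_X(d))=(d^2\cH-d\eta)/2$. Hence $K_U=\frac32(\cH+\eta)-2\sum_m\Delta_m$. It remains to substitute Pandharipande's relation~\cite{Pan}
\[
e\,\eta=-\cH+\sum_m m(e-m)\Delta_m .\qedhere
\]
\end{proof}

\subsection{An effective divisor from syzygies}

We write a map $\PP^1\to\PP^5$ of degree $e$ as a vector $x=(x_0,\dots,x_5)$ of binary forms. Define $q$ and $j$ by
\[
e=5(q+1)-j,\qquad 0\leq j\leq4,
\]
and put
\[
\delta=e+q+1+\frac{jq}{e}.
\]
For $1\leq m\leq e/2$, put $a=\lfloor m/5\rfloor$ and
\begin{equation}\label{eq:vm}
v_m=\binom{m+a+1}{2}-6\binom{a+1}{2}+\frac{jam}{e}.
\end{equation}

\begin{Proposition}\label{prop:theta}
The class
\[
\Theta=\frac{\delta}{2e}\,\cH-\sum_m\left(v_m-\frac{\delta m^2}{2e}\right)\Delta_m
\]
is $\Q$-linearly equivalent to an effective $\Q$-divisor on $P_e$ whose support does not contain $M_e$.
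\end{Proposition}

\begin{Remark}
When $5$ divides $e$, the construction below gives the divisor of curves along which $\Omega_{\PP^5}$ is unbalanced. Divisors of this kind appear in the work of Coskun, Harris and Starr~\cite{CHS,CS2}.
\end{Remark}

\begin{proof}
Consider the multiplication map
\[
\mu_x\colon A=H^0(\cO(q))^{6}\to B=H^0(\cO(e+q)),\qquad \xi\mapsto\xi\cdot x .
\]
We have $\dim B=e+q+1$ and $\dim A-\dim B=j$. The maximal minors of $\mu_x$ form a vector
\[
u(x)\in\Lambda^jA\otimes(\det A)^{-1}\otimes\det B,
\]
of degree $e+q+1$ in $x$. If $\mu_x$ is surjective, then $u(x)$ spans $\Lambda^j\ker\mu_x$. We trivialize the two determinants. Apply the natural map $\Lambda^jA\to\Lambda^j\C^6\otimes H^0(\cO(jq))$ to $u(x)$, followed by a general linear functional on $\Lambda^j\C^6$. The result is a binary form $\psi(x)$ of degree $jq$. For general linear forms $\ell,\ell_1,\ell_2$ on $\C^6$, put
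\[
\theta(x)=\Res(\psi(x),\ell(x)),\qquad R(x)=\Res(\ell_1(x),\ell_2(x)).
\]
For $j=0$ this means $\theta=\psi^e$. These polynomials are $\mathrm{SL}_2$-invariant, of degrees $e\delta$ and $2e$. Hence $\theta^{2e}/R^{e\delta}$ is a rational function on $P_e$. Away from the boundary, $R$ is the equation of a divisor of class~$\cH$.

Let $x$ be a general member of $M_e$. By Proposition~\ref{prop:splitting}, the kernel of $x\colon\cO^6\to\cO(e)$ is $\cO(-q)^j\oplus\cO(-q-1)^{5-j}$. So $\mu_x$ is surjective, and its kernel generates a subbundle of rank~$j$. It follows that $\psi(x)\neq0$, and $\theta(x)\neq0$.

It remains to estimate orders along $\Delta_m$. Take a general arc transverse to $\Delta_m$, with parameter~$\varepsilon$. The total space of the family of curves over it is regular. Contracting the component of degree $m$, we obtain a vector $x_\varepsilon$ of forms over $\C[[\varepsilon]]$. Its entries lie in $\mathfrak m^m$, where $\mathfrak m=(t,\varepsilon)$ is the ideal of the image of that component. The order of $R(x_\varepsilon)$ is $m^2$.

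Let $A'\subset A[[\varepsilon]]$ and $B'\subset B[[\varepsilon]]$ be the sublattices of elements whose entries lie in $\mathfrak m^a$ and $\mathfrak m^{m+a}$, respectively. Since $a\leq q+1$, their colengths are $6\binom{a+1}2$ and $\binom{m+a+1}2$. The map $\mu_{x_\varepsilon}$ sends $A'$ to $B'$. Computing its minors in bases of these lattices gives
\[
u(x_\varepsilon)\in\varepsilon^{w}\Lambda^jA',\qquad w=\binom{m+a+1}2-6\binom{a+1}2 .
\]
Therefore $\psi(x_\varepsilon)\in\varepsilon^w\mathfrak m^{ja}$. The order of a resultant is at least the local intersection number at $\mathfrak m$, which is at least the product of the multiplicities. So $\theta(x_\varepsilon)$ has order at least $ew+jam=ev_m$.

Dividing the divisor of $\theta^{2e}/R^{e\delta}$ by $2e^2$, we obtain an effective representative of $\Theta$. It is supported on the boundary and on the closure of $\{\theta=0\}$.
\end{proof}

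\begin{Corollary}\label{cor:big}
The class $\nu^*\Kvir$ is big on $W$.
\end{Corollary}

\begin{proof}
By~\eqref{eq:Kvir}, we have $\Kvir=2\Theta+c\,\cH+\sum_mk_m\Delta_m$, where
\[
c=\frac{3e-3-2\delta}{2e},\qquad k_m=\frac{3m(e-m)}{2e}-2+2v_m-\frac{\delta m^2}{e}.
\]
The class $\nu^*\cH$ is big, because a general member of $M_e$ is determined by its Chow form. By Proposition~\ref{prop:theta}, it suffices to show that $c>0$ and $k_m\geq0$.

Since $q+1=(e+j)/5$ and $q<e/5$, we have
\begin{equation}\label{eq:delta}
\delta\leq\frac{6e}5+\frac{2j}5 .
\end{equation}
For $e\geq11$ this gives $2\delta\leq(12e+16)/5<3e-3$. For $e=8,9,10$ the values of $2\delta$ are $20+\frac12$, $22+\frac29$ and $24$, while those of $3e-3$ are $21$, $24$ and $27$. Hence $c>0$.

If $m\leq4$, then $v_m=\binom{m+1}2$, and
\[
k_m=cm^2+\frac{(m-1)(4-m)}2>0 .
\]
If $m=5a+i$ with $a\geq1$ and $0\leq i\leq4$, then~\eqref{eq:vm} reads
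\[
v_m=\frac{3m^2}{5}+\frac{i(5-i)}{10}+\frac{jam}{e}.
\]
Using~\eqref{eq:delta}, $m\leq e/2$ and $j\leq4$, we get
\[
k_m\geq\frac{3m(e-m)}{2e}-2-\frac{2ijm}{5e}\geq\frac{3m}4-2-\frac{4i}5=\frac{15a}{4}-2-\frac{i}{20}>0 .\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The morphism $\nu^{-1}(U)\to U$ is proper and birational, and $U$ is smooth. So its relative canonical divisor is effective. By Lemma~\ref{lem:K}, we can write
\[
K_W\sim_\Q\nu^*\Kvir+E+G,
\]
where $E$ is effective and $G$ is supported on $W\setminus\nu^{-1}(U)$. By Corollary~\ref{cor:Z}, every component of $G$ is contained in $Z$. Hence $G+bZ$ is effective for large $b$, and then $K_W+bZ$ is big by Corollary~\ref{cor:big}. By Corollary~\ref{cor:rank}, we may apply Proposition~\ref{prop:criterion} to $(W,\sigma)$. We conclude that $K_W$ is big.
\end{proof}

Sections~\ref{sec:form}--\ref{sec:rank} apply to all $e\geq5$. The hypothesis $e\geq8$ is needed for the inequality $c>0$, which fails in the three remaining degrees.

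\begin{Question}
What is the Kodaira dimension of $M_e$ for $e=5,6,7$?
\end{Question}

\appendix

\section{Proof of the splitting types along a general curve}\label{sec:splitting}

We prove Proposition~\ref{prop:splitting} by induction on the degree, attaching lines to the curve. This is a standard method for curves in projective space, see for instance~\cite{ALY}. Here the lines must lie in $X$, and we have to check that there are enough of them.

We regard binary forms as polynomials in an affine coordinate $t$, and denote the derivative in $t$ by a prime. For a map $x\colon\PP^1\to X$ with image $C$, consider the following spaces of covectors $\xi$ whose entries are polynomials of degree at most $k$:
\[
A_k(x)=\{\xi:\ \xi\cdot x=0\},\qquad B_k(x)=\{\xi:\ \xi\cdot x=\xi'\cdot x=0\}.
\]
If $x$ is an embedding, then
\[
A_k(x)=H^0\big(\Omega_{\PP^5}|_C\otimes H\otimes\cO(k)\big),\qquad B_k(x)=H^0\big(N_{C/\PP^5}^\vee\otimes H\otimes\cO(k)\big).
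\]
The bundle $\Omega_{\PP^5}|_C\otimes H$ has rank $5$ and degree $-e$. The bundle $N_{C/\PP^5}^\vee\otimes H$ has rank $4$ and degree $2-2e$.

\subsection{Attaching lines}

Let $x$ be a general map of degree $e$ and let $p\in\C$ be general, so that $x(p)$ is a general point of~$X$. Let $T_p\subset\C^6$ be the kernel of $\nabla F(x(p))$. All lines in $X$ through $x(p)$ are free. They are therefore parametrized by a smooth complete intersection curve
\[
\Gamma_p\subset\PP\big(T_p/\langle x(p)\rangle\big)\cong\PP^3
\]
of type $(2,3)$. This curve is irreducible, spans $\PP^3$, and lies on a unique quadric, namely the second fundamental form of $X$. We write $v\in\Gamma_p$ if the vector $v\in T_p$ represents a point of~$\Gamma_p$.

\begin{Lemma}\label{lem:attach}
Let $p_1,\dots,p_s$ be distinct general points and let $v_i\in\Gamma_{p_i}$. A general map $\tilde x\colon\PP^1\to X$ of degree $e+s$ satisfies
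\begin{align*}
\dim A_k(\tilde x)&\leq\dim\{\xi\in A_k(x):\ \xi(p_i)\cdot v_i=0\text{ for all }i\},\\
\dim B_k(\tilde x)&\leq\dim\{\xi\in B_k(x):\ \xi(p_i)\cdot v_i=\xi'(p_i)\cdot v_i=0\text{ for all }i\}.
\end{align*}
\end{Lemma}

\begin{proof}
Blow up $\PP^1\times\operatorname{Spec}\C[[\varepsilon]]$ at the points $(p_i,0)$. Map the special fibre to $X$ by $x$ on the main component, and isomorphically onto the line $\langle x(p_i),v_i\rangle$ on the $i$-th exceptional curve. All components are free, so this map is unobstructed and extends to the whole surface. The extension is given by a vector of forms of degree $e+s$,
\[
x_\varepsilon=gx+\varepsilon y+O(\varepsilon^2),\qquad g=\prod_i(t-p_i),
\]
where $x(p_i)$ and $y(p_i)$ span the $i$-th line.

Suppose that $\xi_\varepsilon=\xi+\varepsilon\xi_1+\cdots$ satisfies $\xi_\varepsilon\cdot x_\varepsilon=0$. Then $\xi\cdot x=0$ and $g\,\xi_1\cdot x+\xi\cdot y=0$. Evaluating at $p_i$ gives $\xi(p_i)\cdot v_i=0$. If also $\xi_\varepsilon'\cdot x_\varepsilon=0$, the same conclusions hold for $\xi'$. The flat limits of $A_k(x_\varepsilon)$ and $B_k(x_\varepsilon)$ are thus contained in the spaces on the right-hand side. The lemma follows by semicontinuity and the irreducibility of~$M_{e+s}$.
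\end{proof}

\begin{Lemma}\label{lem:nonzero}
Let $\xi\neq0$ be a covector of degree less than $2e$. Then $\xi(p)\cdot v\neq0$ for general $p$ and general $v\in\Gamma_p$.
\end{Lemma}

\begin{proof}
Otherwise $\xi(p)$ vanishes on $T_p$ for general $p$, so $\xi$ is proportional to $\nabla F(x)$. Since $X$ is smooth, the entries of $\nabla F(x)$ are forms of degree $2e$ without common zeros. Hence $\xi$ has degree at least~$2e$.
\end{proof}

\subsection{The restricted cotangent bundle}

\begin{proof}[Proof of Proposition~\ref{prop:splitting}\,$i)$]
For a line the bundle is $\cO^4\oplus\cO(-1)$. Assume the statement in degree $e$, and put $k=\lfloor e/5\rfloor$. Then $A_{k-1}(x)=0$ and $\dim A_k(x)=5k+5-e\geq1$. By Lemmas~\ref{lem:attach} and~\ref{lem:nonzero}, a general $\tilde x$ of degree $e+1$ satisfies $A_{k-1}(\tilde x)=0$ and $\dim A_k(\tilde x)\leq5k+4-e$. A bundle of rank $5$ and degree $-e-1$ with these properties is balanced.
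\end{proof}

\subsection{The normal bundle}

\begin{proof}[Proof of Proposition~\ref{prop:splitting}\,$ii)$]
In degree $e=2k+1$ the statement is equivalent to $B_{k-1}(x)=0$. For $e=5$, part $i)$ gives $A_0(x)=0$. If $\xi\in B_1(x)$, then $\xi'\in A_0(x)$. So $\xi$ is constant, and hence zero. This proves the case $e=5$.

Assume the statement for $e=2k+1\geq5$. We deduce it for $e+1$ and $e+2$. Let $V$ be the dual of the four-dimensional space $B_k(x)$. Define linear maps $\phi_p,\phi'_p\colon\C^6\to V$ by
\[
\phi_p(v)(\xi)=\xi(p)\cdot v,\qquad\phi'_p(v)(\xi)=\xi'(p)\cdot v .
\]
The space $B_k(x)$ generates the twisted conormal bundle. So $\phi_p$ is surjective, with kernel $\langle x(p),x'(p)\rangle$, and $V_p=\phi_p(T_p)$ is a hyperplane in $V$. Differentiating the equations of $B_k(x)$ gives
\begin{equation}\label{eq:der}
\xi'\cdot x'=-\xi\cdot x'',\qquad\xi''\cdot x=\xi\cdot x'' .
\end{equation}
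In particular $\phi'_p(x'(p))=-\phi_p(x''(p))$. Also $\phi'_p(x(p))=0$.

As $x$ is general and very free, $x'(p)$ is a general tangent direction at $x(p)$. The second fundamental form does not vanish on it, which means that $x''(p)\notin T_p$. Thus $\phi'_p(T_p)\not\subset V_p$. It follows that, for general $v\in\Gamma_p$, the space
\[
\Pi(p,v)=\langle\phi_p(v),\phi'_p(v)\rangle\subset V
\]
is two-dimensional and meets $V_p$ in the line $\langle\phi_p(v)\rangle$.

Lemma~\ref{lem:attach} with $s=1$ now gives $B_{k-1}(\tilde x)=0$ and $\dim B_k(\tilde x)\leq2$ in degree $e+1$. The twisted conormal bundle has degree $-4k-2$, so it is $\cO(-k)^2\oplus\cO(-k-1)^2$, as required.

For degree $e+2$ we need $B_k(\tilde x)=0$. By Lemma~\ref{lem:attach} with $s=2$, it suffices to show that two general planes $\Pi(p,v)$ are transverse. Suppose they are not. They then form an irreducible family of pairwise incident lines in $\PP(V)\cong\PP^3$. Such lines either lie in one plane or pass through one point. The first case contradicts Lemma~\ref{lem:nonzero}, since $k<2e$. So there is a non-zero vector $u\in V$ contained in all the $\Pi(p,v)$.

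Fix a general $p$. If $u\in V_p$, then $\phi_p(v)$ is proportional to $u$ for all $v\in\Gamma_p$. This is impossible, because these vectors span $V_p$. So $V=\C u\oplus V_p$, and for $v\in T_p$ we can write
\[
\phi'_p(v)=\lambda(v)u+\beta(v),\qquad\beta(v)\in V_p .
\]
The condition $u\in\Pi(p,v)$ implies that $\beta(v)\wedge\phi_p(v)=0$ on $\Gamma_p$. Let $Q$ be the equation of the unique quadric through $\Gamma_p$. Then there is $\gamma\in\Lambda^2V_p$ with
\[
\beta(v)\wedge\phi_p(v)=Q(v)\gamma\qquad\text{for all }v\in T_p .
\]
Taking the wedge product with $\phi_p(v)$ gives $\phi_p(v)\wedge\gamma=0$ for all $v\in T_p$. As $\phi_p(T_p)=V_p$ has dimension three, $\gamma=0$. We polarize the identity $\beta(v)\wedge\phi_p(v)=0$ at $x'(p)\in\ker\phi_p$. This gives $\beta(x'(p))\wedge\phi_p(v)=0$ for all $v\in T_p$, and so $\beta(x'(p))=0$.

We have shown that $\phi_p(x''(p))\in\C u$ for general $p$. Choose a non-zero $\xi\in B_k(x)$ annihilated by~$u$. Then $\xi\cdot x''=0$ identically, and~\eqref{eq:der} shows that $\xi'\in B_{k-1}(x)=0$. So $\xi$ is constant, and it lies in $B_{k-1}(x)=0$ as well. This contradiction completes the induction.
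\end{proof}

\end{document}
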